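\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathcal{T}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Multiplicities in the length spectrum]{Multiplicities in the Length Spectrum of a Generic Hyperbolic Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost every closed curve on a closed oriented surface of genus at least three is determined, up to orientation, by its length function on Teichm\"uller space. In genus two the same holds up to the hyperelliptic involution. Hence on a generic hyperbolic surface of genus at least three almost every closed geodesic has multiplicity one, and the number of distinct lengths up to $L$ is asymptotic to $e^L/2L$.
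\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a closed oriented surface of genus $g\geq 2$, with fundamental group $G$ and Teichm\"uller space $\T$. By a \emph{curve} we mean a non-trivial free homotopy class of oriented closed curves. A curve $\a$ has a length function $Y\mapsto l_Y(\a)$ on $\T$. Goldman's Lie algebra of curves \cite{Gol} arose from the Poisson brackets of these functions and of the more general trace functions. Its center is trivial \cite{E,K1}, so a curve is determined by its action on the Goldman algebra. We study to what extent a curve is determined by the length function itself.

Two curves are \emph{length equivalent} if they have the same length function. The \emph{companions} of $\a$ are $\a^{\pm1}$ and, if $g=2$, their images under the hyperelliptic involution $\iota$. They are length equivalent to $\a$. Using examples of Horowitz \cite{Ho}, Randol \cite{Ra} showed that length equivalence classes can be arbitrarily large. Thus the length spectrum of every hyperbolic metric has unbounded multiplicity, and this cannot be removed by perturbing the metric within $\T$.

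For $X\in\T$, the number of curves with $l_X(\a)\le L$ is asymptotic to $e^L/L$ by the prime geodesic theorem \cite{Bu}. We prove that only a vanishing proportion of them are affected by this phenomenon.

\begin{main}\label{one}
For every $X\in\T$ there exists $\eta>0$ with the following property. The number of curves $\a$ with $l_X(\a)\le L$ which are length equivalent to some curve other than a companion of $\a$ is $O(e^L/L^{1+\eta})$.
\end{main}

The \emph{multiplicity} of a closed geodesic is the number of unoriented closed geodesics of the same length. Theorem \ref{one} gives a prime geodesic theorem without multiplicities.

\begin{main}\label{two}
For all $X\in\T$ outside a countable union of proper real analytic subsets the following holds. All but a proportion $O(L^{-\eta})$ of the closed geodesics of length at most $L$ have multiplicity one if $g\ge3$, and multiplicity two if $g=2$. The number of distinct lengths up to $L$ is asymptotic to $e^L/2L$ if $g\ge 3$, and to $e^L/4L$ if $g=2$.
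\end{main}

Goldman's homomorphism from the Lie algebra of curves to functions on the $GL_n$ character variety is never injective \cite{DK}. Whether $SL_3$ traces separate individual curves is a long-standing question \cite{LLM}. We do not settle it for all curves, but we do for almost all.

\begin{main}\label{three}
Let $g\geq3$ and $X\in\T$. All but a proportion $O(L^{-\eta})$ of the curves with $l_X(\a)\le L$ are determined among all curves by their trace function on $\mathrm{Hom}(G,GL_2(\C))$. The same holds for $SL_3(\C)$.
\end{main}

Length equivalent curves have been studied by Anderson \cite{An}, Leininger \cite{Le}, Kapovich, Levitt, Schupp and Shpilrain \cite{KLSS}, and Chas \cite{Ch}. Kabiraj \cite{K2} constructed filling examples from terms of the Goldman bracket. In the opposite direction, McShane and Parlier \cite{MP} showed that the simple closed geodesics of a generic surface have distinct lengths. Ginzburg and Rudnick \cite{GR} studied conditions on the exponents of a word in two generators which exclude unexpected equivalences. The closest counting result known to us is due to Hao \cite{Ha}. For $g\ge3$ and $\epsilon>0$ he found a set of metrics of positive volume for which the number of distinct traces up to $T$ grows faster than $T^{2-\epsilon}$. Theorem \ref{two} gives the asymptotic $T^2/(4\log T)$ for the absolute values of the traces, for almost every metric.
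\vspace{3mm}

\noindent\textbf{Idea of the proof:}\hspace{1mm} It is enough to find a large set of \emph{typical} curves among which length equivalence is trivial. Fix a separating simple closed geodesic $\s$. Along the twist flow of $\s$, the length of $\a$ is encoded by a polynomial $P_\a(x)$. Small $x$ means a large twist. Then $\a$ is a broken geodesic with long segments in the disjoint lifts of $\s$, as in \cite{K1}. A place where $\a$ winds many times around $\s$ in the opposite direction produces a small root of $P_\a$. The influence of the rest of $\a$ on this root decays exponentially with the distance from that place.

Suppose $P_\a=P_\b$. We first compare the smallest roots, while varying the metric on one side of $\s$, and show that $\a$ and $\b$ share a long segment. Suppose this segment ends. Then the roots produced near its end force a certain non-zero polynomial to be very small at more points than its degree, which is impossible. The control of distant parts of the curve is modelled on the Wegner estimate and the removal of double resonances in Anderson localization, see \cite{CKM}. No result from that theory is used.
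\vspace{3mm}

\noindent\textbf{Organization of the paper:} Section 2 encodes curves by words and counts them. Section 3 describes the effect of changing the metric. Section 4 introduces $P_\a$ and its local roots. Section 5 defines typical curves. In section 6 we find a common segment, and in section 7 we extend it. The main theorems are deduced in section 8.

\section{Basics of walls, chains and words}
Fix $X\in\T$ and let $G$ act on $\H$ accordingly. The letters $c,C$ denote positive constants which may change from line to line, and $\asymp$ means equality up to such factors. We refer to \cite{Bu} for hyperbolic trigonometry and Fenchel--Nielsen coordinates.

Fix a simple closed geodesic $\s$ of length $\ell$ which cuts $F$ into a surface $A$ of genus $g-1$ and a surface $B$ of genus one. A \emph{wall} is a lift of $\s$ to $\H$. The distances between distinct walls are bounded below. The walls cut $\H$ into \emph{regions}. The groups $\pi_1(A)$ and $\pi_1(B)$ have limit sets of measure zero, and critical exponents less than $1-c_0$ for some $c_0\in(0,1/2)$ \cite{Be}.

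A \emph{chain} is a sequence of distinct walls $(H_i)$ such that $H_i$ and $H_{i+1}$ bound a common region, and $H_i$ separates $H_{i-1}$ from $H_{i+1}$. We call the index $i$ a \emph{crossing}. If a curve $\a$ meets $\s$, its axis crosses a bi-infinite chain, which $\a$ shifts by $N=i(\a,\s)$. A second chain, and everything attached to it, will be denoted by primes.

Let $H_i^l$ and $H_i^r$ be the endpoints of $H_i$ to the left and to the right of the direction of travel. Let $\zeta_i$ be the projective coordinate on $\partial\H$ which sends $H_i^l,H_i^r,H_{i-1}^r$ to $0,\infty,-1$. Put
$$d_i=d(H_i,H_{i+1}),\qquad y_i=\zeta_i(H_{i+1}^l),\qquad q_i=\frac{\zeta_i(H^r_{i+1})}{\zeta_i(H^l_{i+1})}=\coth^2\frac{d_i}2 .$$
Then $y_i>0$, $q_i$ is bounded, and $q_i-1\asymp e^{-d_i}$. These numbers do not change when the chain is reversed. The function $\log|\zeta_i|$ gives the position of the orthogonal projection to $H_i$. The wall $H_{i+1}$ projects to an interval of length $\log q_i$ starting at $\log y_i$. Different choices of $H_{i+1}$ give disjoint intervals, which proves the following lemma.

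\begin{lemma}\label{sep}
If two chains have the same $H_{i-1},H_i$ and $H_{i+1}\ne H'_{i+1}$, then $|\log(y_i'/y_i)|\ge c\,e^{-\max(d_i,d_i')}$.
\end{lemma}

Fix a wall $H$, lying between regions $\widetilde A$ and $\widetilde B$. Let $u_X(z)$ be the position of the projection of $z\in\partial\H$ to $H$. It is normalized to vanish at a fixed point $z_*\notin\partial H$, and increases from left to right as we cross from $\widetilde A$ to $\widetilde B$. For the opposite direction we use $-u_X$.

The pair $(H_i,H_{i+1})$ determines an oriented orthogeodesic $o_i$ of $A$ or $B$. Every oriented orthogeodesic $o$ is represented by a unique pair $(H,W)$ with $\pm u_X(W^l)\in[0,\ell)$. Call this number $\tau_X(o)$, and let $\bar o$ be the reverse of $o$. Then
\begin{equation}\label{code}
\log y_i=t_i\ell+\tau_X(\bar o_{i-1})+\tau_X(o_i),\qquad t_i\in\Z .
\end{equation}
Chains modulo $G$ correspond bijectively to sequences of \emph{symbols} $\cdots t_io_it_{i+1}o_{i+1}\cdots$ in which the $o_i$ lie alternately in $A$ and $B$. A \emph{word} is a finite block of symbols, and a \emph{letter} is a pair $t_io_i$. The \emph{size} of $t_i$ is $|t_i|\ell$, and that of $o_i$ is $d_i$.

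The \emph{weight} $\omega$ of the word $o_it_{i+1}\cdots t_jo_j$ is $e^{-d(H_i,H_{j+1})}$. An integer $t$ at either end of a word contributes a further factor $e^{-|t|\ell}$. The weight of a set of words is the sum of their weights. Reversal preserves weights.

\begin{lemma}\label{weights}
The following hold, with constants independent of $n$ and $n'$.\\
1) $\omega(ww')\asymp\omega(w)\omega(w')$.\\
2) The words of $n$ letters starting on a given side of $\s$ have total weight $\asymp1$, and each has weight at most $e^{-cn}$. The symbols of size at least $r$ have total weight at most $Ce^{-c_0r}$.\\
3) Let $\mathcal W$ be a set of words of $n$ letters. The words of $n'$ letters containing no member of $\mathcal W$ have total weight at most $C\exp(-c\,\omega(\mathcal W)n'/n)$.\\
4) Let $w$ be a word of $n$ letters. The total number of occurrences of $w$ per period, in all primitive curves with $l_X(\a)\le L$ and $N\ge n$, is at most $Ce^L\omega(w)$.
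\end{lemma}
\begin{proof}
1) Let $i<j<k$, $d=d(H_i,H_j)$ and $d'=d(H_j,H_k)$. Let $h$ be the distance between the feet on $H_j$ of the two common perpendiculars. The feet lie in the projections of $H_{j\pm1}$, so $h=|t_j|\ell+O(1)$. Now use
$$\cosh d(H_i,H_k)=\sinh d\sinh d'\cosh h+\cosh d\cosh d'.$$

2) Fix $H_0$ and a side of it. The projections of all possible walls $H_n$ are disjoint, and they cover $H_0$ up to a null set. This is the argument of Basmajian \cite{Ba}. Their lengths are $\asymp e^{-d(H_0,H_n)}$, which gives the first statement. The second follows from $d(H_0,H_n)\ge cn$, and the third from the bound on the critical exponents.

3) The lengths in 2), divided by $\ell$, define a probability measure on infinite chains starting at $H_0$, modulo its stabilizer. By 1), the conditional probability of an admissible continuation $w$ is $\asymp\omega(w)$. Hence, whatever the past, the next $n+1$ letters contain a member of $\mathcal W$ with probability at least $c\,\omega(\mathcal W)$.

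4) We have $\cosh(l_X(\a)/2)=\cosh(d/2)\cosh(h/2)$, where $d=d(H_0,H_N)$ and $h=|t_0|\ell+O(1)$ is the distance between the feet of the perpendiculars from $H_{\pm N}$. So a full period $ww'$ of $\a$ has weight $\asymp e^{-l_X(\a)}$, and $\omega(w')\ge ce^{-L}/\omega(w)$. Sequences of letters of weight at least $e^{-r}$ correspond to walls within distance $r+O(1)$ of a fixed point. There are at most $Ce^r$ of these.
\end{proof}

\section{Results about changing the metric}
Choose a pair of pants in $A$ with boundary curves $\s,\s_1,\s_2$, where $\s_1\neq\s_2$ if $g\ge3$ and $\s_1=\s_2$ if $g=2$. Extend it to a pants decomposition of $F$. Let $\mathcal S\subset\T$ consist of the metrics obtained from $X$ by changing the Fenchel--Nielsen coordinates of the curves interior to $A$. All of them induce the same metric on $B$, and give $\s$ the length $\ell$. We identify their circles at infinity equivariantly. We write $u_Y,y_i^Y,q_i^Y,d_i^Y$ for the quantities measured in $Y\in\mathcal S$.

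\begin{lemma}\label{change}
Let $Y$ range over a finite subset of $\mathcal S$.\\
1) The function $u_Y-u_X$ is bounded, and $d_i^Y\le Cd_i$. Equation \eqref{code} holds in $Y$, with the same integers $t_i$ and a bounded function $\tau_Y$.\\
2) In the situation of Lemma \ref{sep}, let $e_Y$ be the value of $|1-y_i'/y_i|$ in $Y$. Then $|\log e_Y-\log e_X|\le C(1+d_i)$.\\
3) The given metrics lie on a real analytic arc in $\mathcal S$ which extends to a holomorphic family of quasi-Fuchsian representations over a neighbourhood of a closed Jordan domain $\overline\Omega$, with the arc inside $\Omega$. The $y_i$ and $q_i$ extend holomorphically. For $\lambda\in\overline\Omega$ we have $|y_i(\lambda)|\asymp y_i$ and $|q_i(\lambda)|\le C$, uniformly over all chains.
\end{lemma}
\begin{proof}
1) The function $u_Y-u_X$ is continuous and invariant under the stabilizer of $H$, which acts cocompactly on $\partial\H\setminus\partial H$. So it is bounded. Put $\tau_Y(o)=\pm u_Y(W^l)$, with the same $W$ as before. The bound on $d_i^Y$ holds because the metrics are bi-Lipschitz.

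2) Let $z=H_{i+1}^l$ and $z'=H_{i+1}'^{\,l}$. If $|\log(y_i'/y_i)|$ exceeds a large constant, then $e_Y\asymp e_X$ by 1). Otherwise we may assume that $H_i=H$, and that $z,z'$ lie in a fixed compact subset of $\partial\H\setminus\partial H$. Then $e_X$ and $e_Y$ are comparable to the two visual distances from $z$ to $z'$. Some element of $G$ which moves a base point by at most $d_i+C$ takes $H_{i+1}$ to $H$. It distorts both visual metrics by at most $e^{C(1+d_i)}$. Finally, by 1), the two visual distances from an endpoint of $H$ to any point are comparable.

3) Join the metrics by a real analytic arc and complexify it. Quasi-Fuchsian representations form an open set. Their boundary maps are jointly continuous, and holomorphic in the parameter \cite{MSS}. The numbers $y_i,q_i$ are cross ratios of boundary points, so they extend. The complex length of $\s$ stays equal to $\ell$. Hence the compactness argument of 1) applies to $\log|\zeta|$, where $\zeta$ is the coordinate which sends $H^l,H^r,z_*$ to $0,\infty,1$. This gives the bounds.
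\end{proof}

Let $\Lambda$ be the limit set of $\widetilde A$ with the endpoints of $H$ removed. If $g\geq3$, let $Z$ be the stabilizer of $H$ in $G$. If $g=2$, let $Z$ be generated by a lift of $\iota$ which translates $H$ by $\ell/2$. In both cases $Z$ acts isometrically in every metric.

\begin{lemma}\label{rigid}
There is a non-peripheral element $\g$ of the stabilizer of $\widetilde A$ whose attracting fixed point $z_\infty$ has the following property. If $z'\in\Lambda$ and $u_Y(z')-u_Y(z_\infty)$ is constant on $\mathcal S$, then $z'\in Zz_\infty$.
\end{lemma}
\begin{proof}
Let $E_1,E_2$ be lifts of $\s_1,\s_2$ joined to $H$ by two consecutive seams of the pair of pants. Together with their translates under the stabilizer of $H$, they project to disjoint intervals of $H$ with centers $\ell/2$ apart. The radius $r_1$ of the projection of $E_1$ satisfies
$$\coth r_1=\cosh d(H,E_1)=\frac{\cosh (l(\s_2)/2)+\cosh(\ell/2)\cosh (l(\s_1)/2)}{\sinh(\ell/2)\sinh (l(\s_1)/2)},$$
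and similarly for $r_2$. Thus $r_j\to0$ as $l(\s_j)\to0$, and $r_1=r_2\to\ell/4$ as $l(\s_1)=l(\s_2)\to\infty$.

Cut $\H$ along all lifts of $\s,\s_1,\s_2$, and consider the piece immediately behind $E_1$. Let $\g$ translate along another lift of $\s_1$ or $\s_2$ in the boundary of this piece. Twisting along $\s_1$ keeps the intervals fixed, and makes the projection of $z_\infty$ sweep the interior of the projection of $E_1$.

When $l(\s_1)=l(\s_2)$ is large, the gaps between the intervals are shorter than the intervals. So the projection of $z'$ cannot be confined to a gap, and $z'$ lies behind a translate of $E_1$ or $E_2$. Letting both lengths tend to zero, we see that the constant lies in $\ell\Z$ in the first case, and in $\ell/2+\ell\Z$ in the second. If $g\ge3$ the second case is impossible, since we can make $r_2<r_1$ and twist along $\s_1$. As $u_X$ is injective on $\Lambda$, the lemma follows.
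\end{proof}

Put $W_p=\g^pH$ and $Y_0=X$. Choose $Y_1\in\mathcal S$ such that $\ell_1=l_{Y_1}(\g)$ is larger than $\ell_0=l_X(\g)$. For $k=0,1$, the distance from $H$ to $W_p$ in $Y_k$ is $p\ell_k+O(1)$.

\begin{lemma}\label{finite}
There are $Y_2,\dots,Y_s\in\mathcal S$ such that the following holds for all large $p$ and all small $\delta$. Let $z$ be an endpoint of $W_p$ and let $z'\in\Lambda$. Suppose the numbers $u_{Y_k}(z')-u_{Y_k}(z)$, $0\le k\le s$, are within $\delta$ of each other. Then, after moving $z'$ by an element of $Z$, we have $|u_X(z')-u_X(z)|\le2\delta$.
\end{lemma}
\begin{proof}
We claim that $z_\infty$ has a neighbourhood $U$ such that, for large $p$ and $z'\in U$,
\begin{equation}\label{half}
|u_{Y_1}(z')-u_{Y_1}(z)|\le\tfrac12|u_X(z')-u_X(z)|.
\end{equation}
In $Y_k$ use a projective coordinate in which $\g$ is multiplication by $e^{-\ell_k}$. The identification $\psi$ of the two circles satisfies $\psi(e^{-\ell_0}v)=e^{-\ell_1}\psi(v)$. So $|\psi(v)|\asymp|v|^{\ell_1/\ell_0}$. By Lemma \ref{change}, $\psi$ is Lipschitz at the point $\g^{-p}z\in\partial H$. Hence $|\psi(z')-\psi(z)|/|z'-z|$ is at most $Ce^{-p(\ell_1-\ell_0)}$ if $|z'|\le2|z|$, and at most $C|z'|^{\ell_1/\ell_0-1}$ otherwise. This proves the claim.

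The functions $(u_Y-u_X)(z')-(u_Y-u_X)(z_\infty)$ are continuous on the compact space $\Lambda/Z$. By Lemma \ref{rigid} their only common zero is $z_\infty$. Hence there are finitely many of them which are simultaneously small only on $ZU$. Take these metrics as $Y_2,\dots,Y_s$. Since $z\to z_\infty$ as $p\to\infty$, the hypothesis allows us to move $z'$ into $U$. Then \eqref{half} gives the result.
\end{proof}

From now on we fix $Y_0,\dots,Y_s$, a domain $\Omega$ for them as in Lemma \ref{change}, and $C_*\ge1$ with $d_i^{Y_k}\le C_*d_i$.

\section{The twist polynomial: definition and properties}
A matrix $Q$ acts on a point $\zeta$ through the column $(1,\zeta)^t$, so that $Q(\zeta)=(Q_{21}+Q_{22}\zeta)/(Q_{11}+Q_{12}\zeta)$. A dot denotes the derivative in $\zeta$. If $Q_{11}\ne0$ then
\begin{equation}\label{rank}
\frac{Q}{Q_{11}}=\begin{pmatrix}1\\Q(0)\end{pmatrix}\begin{pmatrix}1&Q^t(0)\end{pmatrix}+\diag\big(0,\dot Q(0)\big).
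\end{equation}
For a chain and a variable $x$, put
$$S_i=\begin{pmatrix}1&1\\1&q_i\end{pmatrix},\qquad D_i=\diag(1,xy_i),\qquad f_i=D_iS_i,\qquad \bar f_i=D_iS_{i-1}.$$
The $\bar f_i$ are the $f_i$ of the reversed chain. On $\D=\{|\zeta|\le1/2\}$ we have
\begin{equation}\label{contract}
|f_i(\zeta)|,\ |\dot f_i(\zeta)|\le C|xy_i|,
\end{equation}
and likewise for $\bar f_i$. This holds uniformly over $\overline\Omega$.

\begin{definition}
The \emph{twist polynomial} of a curve $\a$ meeting $\s$ is $P_\a(x)=\tr(f_0f_1\cdots f_{N-1})$.
\end{definition}

\begin{lemma}\label{poly}
If $\a$ and $\b$ meet $\s$ and are length equivalent, then $N=N'$, and $P_\a=P_\b$ for every $\lambda\in\overline\Omega$.
\end{lemma}
\begin{proof}
Fix a metric. For $x=1$ we have $\zeta_i=f_i(\zeta_{i+1})$, as one checks at $H_{i+1}^l$, $H_{i+1}^r$ and $H_i^r$. A twist along $\s$ keeps the $q_i$ and multiplies all the $y_i$ by one factor $x>0$. So the length $l$ of $\a$ after the twist satisfies
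$$4\cosh^2(l/2)=P_\a(x)^2\Big/\Big(x^N\prod_{i=0}^{N-1} y_i(q_i-1)\Big).$$
Since $P_\a(0)=1$, this function of $x$ determines $N$ and $P_\a$. The identity $P_\a=P_\b$ extends to $\overline\Omega$ by analytic continuation.
\end{proof}

Let $L$ be large. For $b>0$, a crossing $i$ is \emph{$b$-calm} if $|\log y_i|$, $d_{i-1}$ and $d_i$, measured in $X$, are at most $b\log L$. Define
$$\xi^+_{i,n}=S_if_{i+1}\cdots f_{i+n}(0),\quad \xi^-_{i,n}=S_{i-1}\bar f_{i-1}\cdots\bar f_{i-n}(0),\quad h_{i,n}=1+xy_i\xi^+_{i,n}\xi^-_{i,n}.$$

\begin{lemma}\label{local}
Suppose $y_i\ge L^{3b}$ in $X$, and the $n$ crossings on each side of $i$ are $b$-calm. Let $\lambda\in\overline\Omega$. In the disc $|x|\le L^{-2b}$ we have $\xi^\pm_{i,n}=1+O(|x|L^b)$, and $h_{i,n}$ has exactly one zero $x_i$. This zero is holomorphic in $\lambda$, and
$$x_i=-\frac{1+O(L^b/|y_i|)}{y_i},\qquad h_{i,n}(x)=(1+o(1))\Big(1-\frac x{x_i}\Big).$$
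\end{lemma}
\begin{proof}
The first estimate holds in a disc twice as large, by \eqref{contract}. By Cauchy's estimate, $x\xi^+_{i,n}\xi^-_{i,n}$ has derivative $1+o(1)$ in the given disc, and so its difference quotients are $1+o(1)$. By Rouch\'e's theorem it takes the value $-1/y_i$ in $|x|<2/|y_i|$. All the statements follow.
\end{proof}

We call $x_i$ the \emph{local root} at $i$. It is real in each metric $Y_k$. The next lemma measures the influence of a distant wall.

\begin{lemma}\label{read}
Work in one of the metrics $Y_k$. Suppose two chains have the same $H_0,\dots,H_r$, where $1\le r\le n$, and $H_{r+1}\ne H'_{r+1}$. Suppose the crossings $1,\dots,n$ of both are $b$-calm, and $|x|L^b(r+e^{d_r}+e^{d_r'})=o(1)$. Then
$$|\xi^+_{0,n}-\xi'^+_{0,n}|=(1+o(1))\,\Big|1-\frac{y_r'}{y_r}\Big|\prod_{i=1}^r|x|\,y_i\,(q_{i-1}-1).$$
\end{lemma}
\begin{proof}
Let $v_i=f_i\cdots f_n(0)$. Then $v_i=xy_i(1+O(|x|L^b))$. By Lemma \ref{sep}, $v_r-v_r'=(1+o(1))\,x(y_r-y_r')$. Now apply the identity
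$$S_i(v)-S_i(v')=\frac{(q_i-1)(v-v')}{(1+v)(1+v')}$$
$r$ times. The product of the denominators is $1+o(1)$.
\end{proof}

\section{Typical curves}
We choose small positive exponents in the following order:
$$b=\frac1{10C_*},\quad \eta=\frac{c_0b}{11},\quad \epsilon=\frac{\eta}{2(1+\ell_0)},\quad b',\quad a=\frac{\min(\eta,c_0b')}{10},\quad\theta=\frac a{10}.$$
Here $b'$ is sufficiently small in terms of $X$ and $\epsilon$. Constants may depend on these exponents, except in terms written $O(b')$ or $O(b'\log L)$, where they depend only on the metrics $Y_k$. Put
$$m=2\lceil L^a\rceil,\qquad K=\lceil\log^2L\rceil .$$
A crossing is \emph{high} if $y_i\ge L^{1-2\eta}$. It is \emph{rough} if it is not $\theta/10$-calm. We need two kinds of special words, markers and probes.

For markers, let $H_0=H$ be crossed from $\widetilde A$ to $\widetilde B$. Let $H_{-1}=W_p$, where $p=\lfloor\epsilon\log L\rfloor$. Choose $H_1$ with $d_0=O(1)$ and $y_0\asymp L^{1-\eta}$. For a letter $to$ and $k=0,1$, put
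$$\phi_k(to)=\log y_0^{Y_k}-t\ell-\tau_{Y_k}(o)-\tau_{Y_k}(\bar o)-\log\big(q^{Y_k}(o)-1\big).$$
Let $\mathcal W$ be the set of words of $m$ letters whose symbols all have size at most $b'\log L$. By Lemma \ref{weights}, $\omega(\mathcal W)\asymp1$. On the letters of these words, $\phi_k=(1-\eta)\log L+O(b'\log L)$.

\begin{lemma}\label{cycle}
There are a number $\kappa=1+O(b')$ and sets $\mathcal W^-,\mathcal W^+\subset\mathcal W$ of weight at least $c/m$ with the following properties. The words of $\mathcal W^-$ start in $B$, and all partial sums of $\phi_1-\kappa\phi_0$ along them are at least $-O(b'\log L)$. The words of $\mathcal W^+$ start in $A$, and all partial sums along them are at most $O(b'\log L)$.
\end{lemma}
\begin{proof}
Let $\kappa$ be a weighted median of $\sum\phi_1/\sum\phi_0$ on $\mathcal W$. Then $\phi_1-\kappa\phi_0=O(b'\log L)$ on each letter. The words with non-negative total sum carry at least half the weight. As in the classical cycle lemma, rotate such a word so that it starts just after its smallest partial sum. All partial sums are then non-negative. If necessary, rotate by one more letter to start in $B$. This map is at most $m$ to one, and by Lemma \ref{weights} it changes weights by a bounded factor. Its image is $\mathcal W^-$. The set $\mathcal W^+$ is obtained in the same way.
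\end{proof}

A \emph{marker} is the chain $H_{-1},H_0,H_1$, continued forwards by a word of $\mathcal W^+$ and backwards by a word of $\mathcal W^-$. The latter is read in the reversed chain. The markers have total weight at least $cL^{-1+\eta-\epsilon\ell_0}m^{-2}$.

For probes, fix any two consecutive walls $H_{-1},H_0$. The number of orthogeodesics grows exponentially with their length. So we can choose $4K^5+1$ different walls $H_1$ with $d_0\le C\log K$ and $y_0\asymp L^\theta$. Call these choices \emph{types}. By Lemma \ref{sep}, their values of $\log y_0$ differ from each other by at least $K^{-C}$. A \emph{probe} is a crossing of one of these types (up to $G$) together with $2K^4$ crossings on each side, none of the latter being rough. The probes of each type have weight at least $L^{-\theta}K^{-C}$. The \emph{root of a probe} is the zero $x_0$ of $h_{0,K^4}$ in the metric $X$, given by Lemma \ref{local} with $\theta/10$ in place of $b$.

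For an interval of crossings $I=[i,j]$, put $T_I=D_iS_iD_{i+1}\cdots S_{j-1}D_j$. Let $I^-$ and $I^+$ be the intervals of $K^2$ crossings immediately before and after $I$.

\begin{definition}
A primitive curve which meets $\s$ and has $l_X(\a)\le L$ is \emph{typical} if all its companions satisfy the following conditions, where $C_1$ and $M$ are large constants.
\begin{enumerate}
\item[(T1)] Every crossing is $C_1$-calm, and $N\ge L/K$.
\item[(T2)] There are at most $L^{3\eta}$ high crossings per period. The $\lceil L^{8\eta}\rceil$ crossings on each side of a high crossing are $b$-calm.
\item[(T3)] The curve contains a marker.
\item[(T4)] Among any $K^6$ consecutive crossings, at most $M$ are rough.
\item[(T5)] Any $\lfloor L^{2\theta}\rfloor$ consecutive letters contain a probe of each type.
\item[(T6)] Suppose a probe is centered at $0$. Let $I=[i,j]$ with $2K^4<i\le j<N-2K^4$, and suppose $I^\pm$ contain no rough crossing. Put $R=S_{i-1}T_IS_j$, $\nu=T_{I^-}^t(0)$ and $\zeta=T_{I^+}(0)$. Then at the root of the probe,
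$$\big|(1,\nu)\,R\,(1,\zeta)^t\big|\ge L^{-6\theta K}\|R\|.$$
\end{enumerate}
\end{definition}

\begin{lemma}\label{typical}
The number of curves with $l_X(\a)\le L$ which are not typical is $O(e^L/L^{1+\eta})$.
\end{lemma}
\begin{proof}
There are $O(e^{(1-c_0)L})$ curves which are not primitive, or miss $\s$, or are shorter than $L/2$. For the others we use Lemma \ref{weights}. By part 4) of that lemma, it is enough to show that the words which witness a failure have total weight $O(L^{-1-\eta})$.

For (T1), symbols of size at least $C_1\log L-O(1)$ have weight $O(L^{-2})$ if $C_1$ is large. Without them, $L/2\le l_X(\a)\le CN\log L$, so $N\ge L/K$.

For (T2), the letters at a high crossing have weight $O(L^{-1+2\eta})$. So the total number of high crossings in all curves is $O(e^LL^{-1+2\eta})$, and only $O(e^LL^{-1-\eta})$ curves have more than $L^{3\eta}$ of them. The words which violate the second condition have weight $O(L^{-1+10\eta-c_0b})=O(L^{-1-\eta})$.

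For (T3), the words of $\lfloor L/K\rfloor$ letters without a marker have weight at most $C\exp(-cL^{\eta/2-3a}/K)$. For (T5), the corresponding bound is $C\exp(-L^\theta K^{-C})$ for each type. A failure of (T4) needs at least $M/2$ symbols of size at least $(\theta/10)\log L-O(1)$. It has weight at most $(CK^6L^{-c_0\theta/10})^{M/2}$, which is $O(L^{-2})$ for large $M$.

For (T6), fix $i$ and $j$, and consider the word from the letter $-K^4-1$ to the end of $I^+$. It has at most $N$ letters. Put $\delta=L^{-3\theta K}$. If the inequality fails, then
$$\|(1,\nu)R\|<\delta\|R\|\qquad\text{or}\qquad|(1,\nu)R(1,\zeta)^t|<\delta\|(1,\nu)R\|.$$
In the second case, fix all the symbols up to $o_j$. They determine the root of the probe, $R$ and $\nu$. The inequality then confines $\zeta\in\D$ to a set of diameter $O(\delta)$. Apply Lemmas \ref{sep} and \ref{read}, with $\theta/10$ in place of $b$. They show that two continuations without rough crossings which differ in their first $K$ letters give values of $\zeta$ at least $L^{-2\theta K}$ apart. So these $K$ letters are determined, and the possible continuations have weight at most $Ce^{-cK}$.

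In the first case, fix all the symbols except $o_{i-K^2-1},\dots,t_{i-1}$. Neither the root of the probe nor $R$ depends on these. The inequality confines $\nu$ to a set of diameter $O(\delta)$, and the same argument applies to the reversed chain. Summing over $i,j\le CL$ gives weight $O(L^2e^{-cK})$, which is small enough.
\end{proof}

\section{Matching lemma}
\begin{lemma}\label{match}
Let $L$ be large, and let $\a,\b$ be typical and length equivalent. Then a chain of $\a$ and a chain of a companion of $\b$ have $m$ consecutive walls in common, in the same order.
\end{lemma}
\begin{proof}
Let $n=\lceil L^{8\eta}\rceil$ and $J=L^{3\eta}$. By (T2) and Lemma \ref{local}, each high crossing $j$ of $\a$ has a local root $x_j$, the zero of $h_{j,n}$. Similarly $\b$ has local roots $x_j'$. Number the crossings of $\a$ so that a marker is centered at $0$. This crossing is high.
\vspace{2mm}

\noindent\textbf{Claim 1:} For $\lambda\in\overline\Omega$ and $|x|\le L^{-1+3\eta/2}$, there is a holomorphic function $E$ without zeros such that
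\begin{equation}\label{product}
P_\a(x)=E(x)\Big(\prod_{j\text{ high}}(1-x/x_j)+O(e^{-n})\Big).
\end{equation}
The product is over one period. The same holds for $\b$.

At a crossing which is not high, $|xy_i|\le CL^{-\eta/2}$. Let $j<j^*$ be consecutive high crossings, so that $j^*-j>n$. Put $Q=S_jf_{j+1}\cdots f_{j^*-1}$. By \eqref{contract}, $Q_{11}$ is a product of factors $1+v$ with $v\in\D$, so it is not zero. By \eqref{rank} and \eqref{contract},
$$Q/Q_{11}=(1,\xi^+_{j,n})^t\,(1,\xi^-_{j^*,n})+O(L^{-\eta n/3}).$$
Multiply these matrices, inserting the $D_j$, whose norms are at most $L^C$ by (T1). The trace is $\prod h_{j,n}+O(L^{CJ-\eta n/3})$. Now Lemma \ref{local} gives the claim.
\vspace{2mm}

\noindent\textbf{Claim 2:} There is a high crossing $j$ of $\b$ such that $|x_0-x_j'|\le\exp(-cL^\eta)$ in all the metrics $Y_0,\dots,Y_s$.

Let $\rho=\exp(-L^{4\eta})$, and fix $\lambda\in\overline\Omega$. We have $|x_0|\asymp L^{-1+\eta}$. Some circle around $x_0$, of radius between $\rho$ and $2\rho$, stays at distance at least $\rho/4J$ from all the $x_j$. On it the product in \eqref{product} has modulus at least $(\rho/4J)^J\ge\exp(-2L^{7\eta})$. By Rouch\'e's theorem, $P_\a$ has a root inside this circle. By Lemma \ref{poly} it is also a root of $P_\b$. By \eqref{product} for $\b$, it lies within $\rho$ of some $x_j'$.

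So the closed sets $\{\lambda\in\partial\Omega:|x_0-x_j'|\le3\rho\}$ cover $\partial\Omega$. By Harnack's inequality, one of them has harmonic measure at least $c/J$ as seen from each of $Y_0,\dots,Y_s$. The function $\log|x_0-x_j'|$ is subharmonic and negative. Hence it is at most $(c/J)\log(3\rho)$ at these points, which proves the claim.
\vspace{2mm}

Reversing $\b$ does not change its local roots. So after reversing, translating and renumbering, we may assume that $j=0$, and that $\b$ crosses $H_0'=H$ from $\widetilde A$ to $\widetilde B$.
\vspace{2mm}

\noindent\textbf{Claim 3:} After moving the chain of $\b$ by an element of $Z$, we have $H'_{\pm1}=H_{\pm1}$.

By Claim 2 and Lemma \ref{local}, in each metric $Y=Y_k$ we have
$$\big[u_Y(H_1'^{\,l})-u_Y(H_1^l)\big]-\big[u_Y(H_{-1}'^{\,r})-u_Y(H_{-1}^r)\big]=\log(y_0'/y_0)=O(L^{-1/2}).$$
The first bracket does not depend on $k$, because the metrics agree on $B$. So Lemma \ref{finite} applies to the second. After moving the chain by an element of $Z$, both brackets are $O(L^{-1/2})$ in $X$. The four walls are within distance $b\log L$ of $H$. Lemma \ref{sep}, applied in both directions, now gives the claim. This move replaces $\b$ by a companion and changes none of the numbers $y_i',q_i'$.
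\vspace{2mm}

Suppose the lemma is false. Then the chains agree exactly from $H_{-r^-}$ to $H_{r^+}$, where $1\le r^\pm\le m$. In the metric $Y_k$, for $k=0,1$, put $x=x_0$ and
$$\Delta_k^\pm=-\log|\xi^\pm_{0,n}-\xi'^\pm_{0,n}|.$$
We have $|x|=(1+O(L^{-1/2}))/y_0$, and Lemma \ref{read} applies by the choice of $b$. Let $e^\pm_k$ be the factor $|1-y'_r/y_r|$ at $r=\pm r^\pm$. Let $\Sigma_k^\pm$ be the sum of $\phi_k$ over the first $r^\pm$ letters of the word from $\mathcal W^\pm$ in the marker. Using \eqref{code}, we get
\begin{align*}
\Delta_k^+&=\Sigma^+_k-\log e_k^++O(b'\log L),\\
\Delta_k^-&=\Sigma^-_k-\log e_k^-+p\ell_k+O(b'\log L).
\end{align*}
The term $p\ell_k$ comes from the factor $q_{-1}-1$.

In particular $\Delta_k^\pm\le Cm\log L$, which is much smaller than $L^\eta$. By Claims 2 and 3 and Lemma \ref{local},
$$\xi^+_{0,n}\xi^-_{0,n}-\xi'^+_{0,n}\xi'^-_{0,n}=O(\exp(-cL^\eta)).$$
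All four factors are $1+o(1)$. Hence $\Delta_k^+=\Delta_k^-+o(1)$ for $k=0,1$.

By Lemma \ref{change}, $\log e_1^\pm-\log e_0^\pm=O(b'\log L)$. By (T2) and Lemma \ref{sep}, $|\log e_0^\pm|\le\log L$. Therefore Lemma \ref{cycle} gives
$$\Delta_1^+-\kappa\Delta_0^+\le O(b'\log L),\qquad \Delta_1^--\kappa\Delta_0^-\ge\epsilon(\ell_1-\ell_0)\log L-O(b'\log L).$$
The two left sides differ by $o(1)$. This is impossible when $b'$ is small enough in terms of $\epsilon$.
\end{proof}

\section{Extension lemma}
In this section we work in the metric $X$, and $x$ is real.

Consider a typical curve with a probe centered at $0$, and let $x_0$ be the root of the probe. Divide the rough crossings among $1,\dots,N-1$ into maximal groups in which successive members are at most $2K^2$ apart. If $I$ is the interval spanned by a group, call $I^-\cup I\cup I^+$ a \emph{tile}. These tiles are disjoint. By (T4) each has $O(K^2)$ crossings. Each remaining crossing among $1,\dots,N-1$ is a tile by itself.

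\begin{lemma}\label{tile}
Let $|x-x_0|\le L^{-K^3}$. For every tile $[i,j]$, the maps $f_i\cdots f_j$ and $\bar f_j\cdots\bar f_i$ send $\D$ into itself with Lipschitz constant at most $1/2$.
\end{lemma}
\begin{proof}
The two maps are $T_{[i,j]}S_j$ and $T_{[i,j]}^tS_{i-1}$. So it is enough to show that $T_{[i,j]}$ is a non-zero multiple of $\diag(1,0)+o(1)$. At a crossing which is not rough, $|xy_i|\le CL^{-9\theta/10}$. This settles the tiles with one crossing.

For the other tiles the matrix is $T_{I^-}RT_{I^+}$, in the notation of (T6). By (T1), the entries of $R$ are polynomials in $x$ with coefficients at most $L^{CK^2}$, and $\|R\|\ge|\det R|^{1/2}\ge L^{-CK^2}$. The derivatives of $\nu$ and $\zeta$ in $x$ are at most $L^C$. Hence the inequality of (T6) holds at $x$, up to a factor $2$. By \eqref{rank} and \eqref{contract}, up to non-zero scalars,
$$T_{I^-}=(1,o(1))^t(1,\nu)+O(L^{-\theta K^2/2}),\qquad T_{I^+}=(1,\zeta)^t(1,o(1))+O(L^{-\theta K^2/2}).$$
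Multiply out and divide by $(1,\nu)R(1,\zeta)^t$. The error is $O(L^{6\theta K-\theta K^2/2})=o(1)$.
\end{proof}

\begin{lemma}\label{extend}
Let $L$ be large, and let $\a,\b$ be typical and length equivalent. If their chains have $m$ consecutive walls in common, in the same order, then $\a=\b$.
\end{lemma}
\begin{proof}
If the chains agree forever in the forward direction, then the two axes have the same attracting endpoint. As both curves are primitive, $\a=\b$. So suppose that $H_i=H_i'$ for $r-m<i\le r$, and $H_{r+1}\ne H'_{r+1}$.

By (T4) there is $r_*\in[r+K^5,r+2K^5]$ such that neither chain has a rough crossing within $K^3$ of $r_*$. Put
$$V(x)=f_r\cdots f_{r_*-1}\,(1,0)^t,\qquad \Pi(x)=\det\big(V(x),V'(x)\big)/x .$$
Then $\Pi$ is a polynomial of degree at most $4K^5$, and $\Pi(0)=y_r'-y_r$. By (T1) and Lemma \ref{sep},
\begin{equation}\label{big}
|\Pi(0)|\ge L^{-C}.
\end{equation}

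Fix a type. By (T5), the common segment contains a probe of this type between the crossings $r-3L^{2\theta}$ and $r-L^{2\theta}$. Renumber so that it is centered at $0$. It is a probe of both curves, with the same root $x_0$.
\vspace{2mm}

\noindent\textbf{Claim 1:} $P_\a$ has a root $x$ with $|x-x_0|\le L^{-K^3}$.

Let $Q=S_0f_1\cdots f_{N-1}$, and put $\xi^+=Q(0)=\xi^+_{0,N-1}$ and $\xi^-=Q^t(0)=\xi^-_{0,N-1}$. Lemma \ref{tile} shows that, on the given interval, $\xi^\pm=1+o(1)$, $Q_{11}\ne0$ and $|\dot Q(0)|\le C2^{-N/K^3}$. By \eqref{rank},
\begin{equation}\label{root}
P_\a(x)/Q_{11}=1+xy_0\xi^+\xi^-+O(2^{-N/K^3}).
\end{equation}
By \eqref{contract}, the right side is $h_{0,K^4}(x)+O(L^{-\theta K^4/2})$. By Lemma \ref{local} it has opposite signs at $x_0\pm L^{-K^3}$. This proves the claim.
\vspace{2mm}

\noindent\textbf{Claim 2:} At this root, $|\Pi(x)|\le L^{-\theta K^5/3}$.

By Lemma \ref{poly}, $x$ is also a root of $P_\b$, and \eqref{root} holds for $\b$ as well. So $\xi^+\xi^--\xi'^+\xi'^-=O(2^{-N/K^3})$. Going backwards from the probe, the two curves have at least $m/(3K^3)$ tiles in common. By Lemma \ref{tile}, $|\xi^--\xi'^-|\le C2^{-m/(3K^3)}$. Since $N\ge m$, the same bound holds for $|\xi^+-\xi'^+|$.

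By (T1), each $f_i$ and each $S_i$ is $L^C$-bi-Lipschitz in the spherical metric. The map $S_0f_1\cdots f_{r-1}$ is the same for both curves, and $r\le3L^{2\theta}$. Applying its inverse, we find that $f_r\cdots f_{N-1}(0)$ and $f'_r\cdots f'_{N-1}(0)$ are at spherical distance at most $\exp(-L^{a/2})$.

Next we truncate at $r_*$. This crossing is a tile by itself, so $f_{r_*}\cdots f_{N-1}(0)\in\D$. The interval $[r,r_*-1]$ consists of a part of one tile followed by whole tiles. By (T4), all but $O(K^2)$ of its crossings are tiles by themselves, and each of those contracts $\D$ by a factor $CL^{-9\theta/10}$. Hence $f_r\cdots f_{N-1}(0)$ is within spherical distance $L^{-\theta K^5/2}$ of $f_r\cdots f_{r_*-1}(0)$. The same holds for $\b$.

Thus the angle between the lines spanned by $V(x)$ and $V'(x)$ is $O(L^{-\theta K^5/2})$. By (T1) and (T4), both vectors have norm at most $C^{K^5}L^C$. As $|x|\asymp L^{-\theta}$, the claim follows.
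\vspace{2mm}

The polynomial $\Pi$ does not depend on the type. We have found $4K^5+1$ points $x^{(j)}$, one for each type, at which Claim 2 holds. By Lemma \ref{local}, $x^{(j)}=-(1+O(L^{-9\theta/10}))/y_0^{(j)}$. By the choice of the types, $|x^{(i)}|\le K^C|x^{(i)}-x^{(j)}|$ for $i\ne j$. Lagrange interpolation gives
$$|\Pi(0)|\le\sum_j|\Pi(x^{(j)})|\prod_{i\ne j}\frac{|x^{(i)}|}{|x^{(i)}-x^{(j)}|}\le K^{CK^5}L^{-\theta K^5/3}.$$
Since $\log K=o(\log L)$, this contradicts \eqref{big}.
\end{proof}

\section{Multiplicities of closed geodesics}

\begin{proof}[Proof of Theorem \ref{one}]
Let $L$ be large. By Lemmas \ref{match} and \ref{extend}, two typical curves which are length equivalent are companions. Suppose a typical curve $\a$ is length equivalent to a curve $\b$ which is not a companion of $\a$. Then $l_X(\b)\le L$, and $\b$ is not typical. A given $\b$ arises in this way from at most four typical curves, since all of them are length equivalent to each other. So the number of curves to be counted is at most five times the number in Lemma \ref{typical}.
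\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
If $\a$ and $\b$ are not length equivalent, then $\{Y:l_Y(\a)=l_Y(\b)\}$ is a proper real analytic subset of $\T$. Let $X$ lie outside all these sets. Then curves of equal length in $X$ are length equivalent. By Theorem \ref{one}, with $O(e^L/L^{1+\eta})$ exceptions, a curve of length at most $L$ shares its length only with its companions.

No curve equals its inverse. So for $g\ge3$ there are exactly two companions, and they form one unoriented geodesic. For $g=2$ there are four, unless a lift of $\iota$ preserves the axis. If that lift is a translation, the curve is a square in the extension of $G$ by $\iota$. If it is a half-turn, the curve is determined by a geodesic arc of length at most $L/2$ between fixed points of $\iota$. Each case accounts for $O(e^{L/2})$ curves. The theorem now follows from the prime geodesic theorem.
\end{proof}

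\begin{proof}[Proof of Theorem \ref{three}]
Fuchsian representations of $G$ lift to $SL_2(\C)$, which embeds in $GL_2(\C)$ and in $SL_3(\C)$. Hence curves with the same trace function for either group are length equivalent. By Theorem \ref{one}, it remains to distinguish $\a$ from $\a^{-1}$.

In $GL_2(\C)$, scalar representations do this unless $\a$ is null-homologous. There are $O(e^L/L^{g+1})$ such curves \cite{PS}. For $Q\in SL_3(\C)$ we have $\tr Q-\tr Q^{-1}=\det(Q-1)$. The group $G$ is residually free \cite{Bau}, and non-trivial word maps on $SL_3(\C)$ are dominant \cite{Bo}. So some representation sends $\a$ to a matrix without the eigenvalue $1$, and this representation distinguishes $\a$ from $\a^{-1}$.
\end{proof}

\end{document}
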